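\documentclass[a4paper]{amsart}

\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ree}{Re}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
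\newtheorem*{conventions}{Conventions}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Vanishing cycles and special Lagrangian spheres in K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a K3 surface with any Ricci-flat K\"ahler metric. We show that
every vanishing cycle in $X$ is an iterated extension, in the Fukaya
category, of special Lagrangian spheres with non-increasing phases, and
that these spheres are uniquely determined. It follows that a vanishing
cycle is isomorphic to a special Lagrangian sphere exactly when it is
stable. This establishes the Floer-theoretic form of the conjectures of
Thomas-Yau and Joyce for vanishing cycles in K3 surfaces. The proof uses
neither mirror symmetry nor mean curvature flow. Its main step describes
the special Lagrangian spheres created by deforming an arbitrary
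configuration of smooth rational curves, such as a reducible Kodaira
fibre: they are the stable spherical objects of the abelian category
which the curves generate.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

Let $(X,\omega)$ be a K3 surface with a Ricci-flat K\"ahler form, and let
$\Omega$ be a holomorphic volume form, scaled so that
$\Omega\wedge\overline\Omega=2\omega^2$. We call $\Omega$ a
\emph{Calabi-Yau structure} on the symplectic manifold $(X,\omega)$; it
determines the complex structure and the metric. A graded Lagrangian $L$
has a phase function $\theta_L:L\to\R$ satisfying
\[
 \Omega|_L=e^{i\pi\theta_L}\vol_L ,
\]
and $L$ is \emph{special} if $\theta_L$ is a constant $\phi(L)$. The
problem we address is to decide which Lagrangian spheres have a special
representative, and to describe those which have none.

Hyperk\"ahler rotation turns special Lagrangian spheres into smooth
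rational curves, so the Riemann-Roch theorem answers the question in
homology. However, one homology class can contain infinitely many
Lagrangian spheres which are distinguished by Floer cohomology
\cite{Sei99}, and at most one of them is special. Thomas and Yau
conjectured that the Lagrangians with a special representative are
singled out by a stability condition \cite{Tho01,TY02}. In Joyce's
version of the conjecture, every object of the derived Fukaya category
has a Harder-Narasimhan filtration whose factors are special Lagrangian
\cite[Conjecture~3.2]{Joy15}. We prove these two assertions for vanishing
cycles.

Let $\cK$ be the set of Calabi-Yau structures on $(X,\omega)$ which can be
joined to $\Omega$ by a piecewise smooth path. We call a Lagrangian sphere
a \emph{vanishing cycle} if it is Hamiltonian isotopic to a sphere which
is special for some member of $\cK$. This class contains the usual
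vanishing cycles of nodal degenerations (Remark~\ref{rem:vanishing}), and
it is closed under Dehn twists in its members
(Corollary~\ref{cor:twists}). Write $\cD$ for the derived Fukaya category
of graded Lagrangian spheres in $(X,\omega)$, recalled in
Section~\ref{subsec:fukaya}.

\begin{theorem}\label{thm:main}
Let $L$ be a graded vanishing cycle in $(X,\omega,\Omega)$. There are
graded special Lagrangian spheres $S_1,\ldots,S_n$ with
\[
 \phi(S_1)\ge\phi(S_2)\ge\cdots\ge\phi(S_n),
\]
and exact triangles in $\cD$
\[
 E_{j-1}\longrightarrow E_j\longrightarrow S_j\longrightarrow E_{j-1}[1]
 \qquad(1\le j\le n),
\]
with $E_0=0$ and $E_n\cong L$. The spheres $S_j$ are unique up to
permuting those of equal phase. They satisfy
\[
 \sum_j[S_j]=[L],\qquad
 \min\theta_L\le\phi(S_n)\le\phi(S_1)\le\max\theta_L .
\]
\end{theorem}

The class $[\omega]$ need not be rational, and $\Omega$ need not be
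generic. We prove the theorem by following $L$ along a path of
Calabi-Yau structures, starting at one for which it is special. The
special Lagrangian spheres change when several of them acquire the same
phase. We describe this change by a sequence of flops, each of which acts
on $(X,\omega)$ as a Dehn twist. A lemma of Mukai shows that no Lagrangians
other than spheres are needed, and the Hodge index theorem bounds the
total volume of the factors along the path.

Call a graded Lagrangian sphere $L$ \emph{unstable} if there are distinct
graded special Lagrangian spheres $S,S'$ with
\begin{equation}\label{eq:unstable}
 \HF^0(S,L)\ne0,\qquad \HF^0(L,S')\ne0,\qquad \phi(S)\ge\phi(S'),
\end{equation}
and \emph{stable} otherwise.

\begin{corollary}\label{cor:thomas-yau}
A graded vanishing cycle is isomorphic in $\cD$ to a special Lagrangian
sphere if and only if it is stable. That sphere is then unique.
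\end{corollary}

\begin{corollary}\label{cor:gap}
Let $S$ be a graded special Lagrangian sphere. There is an $\epsilon>0$
such that every graded vanishing cycle $L$ with $[L]=[S]$ and
$\max\theta_L-\min\theta_L<\epsilon$ is isomorphic to an even shift
of~$S$.
\end{corollary}

\subsection{Kodaira fibres and wall-crossing}

Our starting point is Lekili's computation of the wrapped Fukaya category
of a neighbourhood of a Kodaira fibre, for the real part of a holomorphic
two-form \cite{Lek26}. The answer is the category of perfect modules over
an algebra concentrated in degree zero. The geometric reason is that
holomorphic curves are Lagrangians of one and the same phase
\cite[Section~4.1]{Lek26}. Joyce's conjecture predicts an abelian category
of this kind for each phase, and it predicts how these categories change
with the metric. The next theorem verifies the latter prediction for
spheres.

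Let $X_0$ be the complex structure on $X$ in which the special Lagrangians
of phase zero are holomorphic. It carries a holomorphic two-form
$\omega-i\beta_0$. Its small deformations $X_t$, with holomorphic two-form
$\omega-i\beta_t$, are parametrised by the class $t=[\beta_t]$. Curves in
$X_t$ are Lagrangian for $\omega$, and we grade them with phase zero. Let
$\cA\subset\cD$ be the extension closure of the smooth rational curves in
$X_0$. It is an abelian category of finite length, and each of its objects
has a homology class. Following King \cite{Kin94}, call a nonzero
$E\in\cA$ \emph{$t$-stable} if $t\cdot[E]=0$ and $t\cdot[F]<0$ for every
subobject $0\ne F\subsetneq E$.

\begin{theorem}\label{thm:wall}
Let $\delta$ be an effective class on $X_0$ with $\delta^2=-2$. For all
$t$ sufficiently close to $[\beta_0]$ with $t\cdot\delta=0$, the following
hold.
\begin{enumerate}
\item A smooth rational curve of class $\delta$ in $X_t$ is isomorphic in
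$\cD$ to a $t$-stable object of $\cA$ of class $\delta$.
\item Every $t$-stable object of $\cA$ of class $\delta$ is isomorphic to
such a curve.
\end{enumerate}
\end{theorem}

If $X_0$ is elliptic and has a reducible fibre, the theorem applies to
every positive real root of the corresponding affine diagram. It applies
equally to indefinite configurations of curves, and to surfaces with
infinitely many smooth rational curves.

\subsection{Earlier work and remaining questions}

Stability conditions with special Lagrangian stable objects were
constructed for $A_n$ Milnor fibres by Thomas \cite{Tho06}, and for flat
surfaces by Haiden, Katzarkov and Kontsevich \cite{HKK17}. Lotay and
Oliveira proved versions of the Thomas-Yau conjectures for
circle-invariant Lagrangians in Gibbons-Hawking spaces \cite{LO24}, and Li
developed a variational approach for exact Lagrangians \cite{Li22}. For K3
surfaces, Lai, Lin and Schaffler studied decompositions of homology
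classes into special Lagrangian classes \cite{LLS21}. Mirror symmetry
\cite{Sei15,SS20,HK25} transports Bridgeland's stability conditions
\cite{Bri08} to the Fukaya categories of many K3 surfaces, but does not by
itself relate their stable objects to the Ricci-flat metric. We are not
aware of an earlier result like Theorem~\ref{thm:main} for a compact
simply connected Calabi-Yau manifold.

\begin{remark}\label{rem:credit}
Several ingredients are known. The case of Theorem~\ref{thm:wall} in which
$\delta$ is the sum of two curves meeting once is the basic example of
\cite{Tho01}. The degree estimate in Lemma~\ref{lem:index} comes from
\cite{TY02}. The relation between flops and Dehn twists goes back to
Kronheimer and Seidel \cite{Kro97,Sei08}. Lemma~\ref{lem:reflection} is
the reflection functor argument for preprojective algebras \cite{SY13};
compare the totally semistable walls of \cite{BM14}. The use of Mukai's
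lemma to confine attention to spherical objects follows
\cite{HMS08,Huy12}, and the continuity argument is modelled on
\cite{Bri07,Bri08}.
\end{remark}

\begin{remark}\label{rem:limits}
Our results do not give the full conjectures. We obtain isomorphisms in
the Fukaya category, as in Joyce's formulation, rather than Hamiltonian
isotopies, and we say nothing about mean curvature flow. We do not
construct a stability condition on all of $\cD$, which would require
special Lagrangians of higher genus, including singular ones. Finally, we
do not show that every Lagrangian sphere is a vanishing cycle; this is a
form of a question of Donaldson \cite{Don00}.
\end{remark}

\subsection{Organisation}

Section~\ref{sec:geometry} recalls hyperk\"ahler rotation and the
deformation theory we need. Section~\ref{sec:floer} constructs the abelian
category attached to each phase. Section~\ref{sec:wall} compares flops
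with reflection functors and proves Theorem~\ref{thm:wall}.
Section~\ref{sec:filtrations} deduces Theorem~\ref{thm:main} and its
corollaries.

\begin{conventions}
Spheres are smooth and embedded. We identify $H_2(X)$ with $H^2(X)$. A
\emph{root} is a class $\delta\in H_2(X;\ZZ)$ with $\delta^2=-2$ and
$[\omega]\cdot\delta=0$. Its reflection is
$s_\delta(\gamma)=\gamma+(\gamma\cdot\delta)\delta$, and we put
$Z(\gamma)=\int_\gamma\Omega$.

Since $X$ is simply connected and $c_1(X)=0$, the bundle of oriented
Lagrangian planes has a unique fibrewise universal cover. Its points are
the graded planes of \cite{Sei00}. A Calabi-Yau structure includes a
choice of real-valued phase function on this cover. The choice is unique
up to an even integer, and we continue it continuously in families. Thus
gradings of Lagrangians do not depend on $\Omega$, although their phases
do. The shift $L[1]$ has phase $\theta_L+1$. A Dehn twist is graded so as
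to act trivially away from its support. As $H^1(X;\R)=H^1(S^2;\R)=0$,
symplectic isotopies of $X$ are Hamiltonian, and so are Lagrangian
isotopies of spheres.
\end{conventions}

\section{Special Lagrangian spheres and their deformations}
\label{sec:geometry}

We collect the facts about K3 surfaces which are used later. A general
reference is \cite[Chapter~VIII]{BHPV04}.

\subsection{Hyperk\"ahler rotation}

A \emph{holomorphic structure} on $(X,\omega)$ is a closed real two-form
$\beta$ with $\beta\wedge\omega=0$ and $\beta^2=\omega^2$. It determines a
complex K3 surface $X_\beta$ with holomorphic two-form $\omega-i\beta$. A
root lies in $\Pic(X_\beta)$ exactly when $[\beta]$ vanishes on it.

A form $\Omega=\kappa+i\beta$ is a Calabi-Yau structure if and only if
$\beta$ is a holomorphic structure and $\kappa$ is a K\"ahler form on
$X_\beta$ with $\kappa^2=\omega^2$. By Yau's theorem \cite{Yau78}, each
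K\"ahler class of square $[\omega]^2$ contains exactly one such $\kappa$,
which depends smoothly on parameters.

A graded Lagrangian plane has integer phase if and only if $\beta$
vanishes on it, that is, if and only if it is a complex line in $X_\beta$.
Hence the special Lagrangian spheres of phase zero are the smooth rational
curves in $X_\beta$. Any other phase $\phi$ is reduced to zero by
replacing $\Omega$ with $e^{-i\pi\phi}\Omega$.

By Riemann-Roch, a root $\delta\in\Pic(X_\beta)$ or its negative is
effective, according to the sign of its \emph{degree}
$[\kappa]\cdot\delta$. In particular $Z(\delta)\ne0$ for every root. If
$C$ is a smooth rational curve and $k\ge0$, then $kC$ is the only
effective divisor in its class, because $C^2=-2$.

\begin{lemma}\label{lem:descent}
Let $\delta\in\Pic(X_\beta)$ be an effective root which is not the class
of a smooth rational curve. There is a smooth rational curve $C$ with
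$\delta\cdot C<0$, and $s_C\delta$ is an effective root of smaller degree.
\end{lemma}

\begin{proof}
Let $D$ be an effective divisor of class $\delta$. Since $D^2<0$, some
component $C$ has $D\cdot C<0$. Then $C^2<0$, so $C$ is a smooth rational
curve by adjunction. The degree of $s_C\delta$ is smaller than that of
$\delta$.

Write $D=mC+D'$, where $D'$ does not contain $C$. Our hypothesis gives
$D'\ne0$, and $s_C\delta=[D']+k[C]$ for an integer $k$. If $-s_C\delta$
were the class of an effective divisor $G$, then $G+D'$ would be an
effective divisor of class $-k[C]$ other than a multiple of $C$. This is
impossible, so $s_C\delta$ is effective.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $\Omega_u$, $0\le u\le1$, be a smooth path of Calabi-Yau structures,
with period maps $Z_u$.
\begin{enumerate}
\item For each $m>0$, only finitely many roots satisfy $|Z_u(\delta)|\le m$
for some $u$.
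\item There is a constant $K$ such that
$|\partial_uZ_u(\delta)|\le K|Z_u(\delta)|$ for every $u$ and every root
$\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes $[\omega]$, $[\Ree\Omega_u]$, $[\Im\Omega_u]$ are orthogonal,
have the same square $v>0$, and span a maximal positive subspace of
$H_2(X;\R)$. Reversing the sign of the intersection form on its orthogonal
complement gives a Euclidean norm, for which
\[
 \|\delta\|_u^2=2v^{-1}|Z_u(\delta)|^2+2
\]
whenever $\delta$ is a root. These norms are uniformly equivalent, which
proves (1). Since $Z_u(\delta)$ never vanishes, (1) gives a positive lower
bound for $|Z_u(\delta)|$, independent of $u$ and $\delta$. Hence
$\|\delta\|_u$ is at most a constant multiple of $|Z_u(\delta)|$, and (2)
follows.
\end{proof}

\subsection{The local family}
\label{subsec:family}

Fix a Calabi-Yau structure $\Omega=\kappa_0+i\beta_0$, and put
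$X_0=X_{\beta_0}$ and $t_0=[\beta_0]$. Let $\cS\to B$ be the universal
deformation of $X_0$ together with its holomorphic two-form. The local
Torelli theorem identifies $B$ with a neighbourhood of $[\omega]-it_0$ in
the quadric $\{\sigma^2=0\}\subset H^2(X;\C)$. The periods with real part
$[\omega]$ are parametrised by a neighbourhood $T$ of $t_0$ in
\[
 \{t\in H^2(X;\R): t\cdot[\omega]=0,\ t^2=[\omega]^2\}.
\]
By Moser's argument, we may trivialise $\cS$ smoothly over $T$ so that
each holomorphic two-form has real part $\omega$. This gives holomorphic
structures $\beta_t$ with $[\beta_t]=t$, and we write $X_t=X_{\beta_t}$.
K\"ahler forms persist under small deformations. Yau's theorem therefore
extends $\Omega$ to a smooth family of Calabi-Yau structures
\[
 \Omega_t=\kappa_t+i\beta_t\qquad(t\in T).
\]
Curves in $X_t$ are graded so as to have phase zero for $\Omega_t$.

\begin{lemma}\label{lem:family}
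\begin{enumerate}
\item Let $\beta'_u$ be a smooth family of holomorphic structures with
$\beta'_{u_0}=\beta_0$, and put $t(u)=[\beta'_u]$. For $u$ near $u_0$
there is a smooth family of symplectomorphisms $g_u$ with
$g_{u_0}=\mathrm{id}$ and $g_u^*\beta_{t(u)}=\beta'_u$.
\item Let $C\subset X_0$ be a smooth rational curve. For $t$ near $t_0$,
it extends to a smooth family of graded spheres $C_t$, special for
$\Omega_t$. The phase of $C_t$ is close to zero and has the sign of
$t\cdot C$. In particular, $C_t$ is a curve in $X_t$ when $t\cdot C=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Completeness of the universal deformation gives a smooth family of
biholomorphisms $g_u:X_{\beta'_u}\to X_{t(u)}$ starting at the identity.
They preserve the classes of the holomorphic two-forms, hence the forms
themselves. This proves (1).

The line bundle $\mathcal O(C)$ extends over the hypersurface
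$B_C\subset B$ where the period of $C$ vanishes. By Riemann-Roch and
semicontinuity, it has a one-dimensional space of sections on each nearby
fibre. Thus $C$ extends to a smooth family of curves over $B_C$. Now let
$\pi\phi(t)$ be the argument of $\int_C\Omega_t$ which is close to zero.
The holomorphic structures $\Im(e^{-i\pi\phi(t)}\Omega_t)$ have period
zero on $C$. Applying (1) to them gives (2).
\end{proof}

\begin{remark}\label{rem:vanishing}
Biquard and Rollin show that, close to a nodal degeneration, the usual
vanishing cycle has a Hamiltonian stationary representative \cite{BiR15}.
In a Ricci-flat manifold the phase of such a representative is harmonic,
hence constant. Any other fibre of the family carries the Calabi-Yau
structure obtained from this one along a path, by Yau's theorem and
Moser's argument. This explains our terminology. It is not used in the
proofs.
\end{remark}

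\section{Floer cohomology and the category of a fixed phase}
\label{sec:floer}

In this section the Calabi-Yau structure is fixed. We show that the
special Lagrangian spheres of each phase are the simple objects of an
abelian category, and we prove the uniqueness part of
Theorem~\ref{thm:main}.

\subsection{The Fukaya category}
\label{subsec:fukaya}

Let $\Lambda$ be the universal Novikov field over $\C$, which is
algebraically closed. Let $\cD$ be the $\Lambda$-linear triangulated
category of twisted complexes of graded Lagrangian spheres in
$(X,\omega)$. A sphere has a unique spin structure, and $H^1(S^2)=0$
leaves no choice of rank-one local system or bounding cochain. For the
construction of $\cD$ and for Seidel's exact triangle in this setting, see
\cite[Sections~8 and~9]{Sei15} and \cite[Section~2]{SS20}, or
\cite{FOOO09,Oh11}. We use only the following standard properties.

\begin{enumerate}
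\item[(F1)] Hamiltonian isotopic graded spheres are isomorphic, and
$\Hom^*(L,L)\cong H^*(S^2;\Lambda)$. The space $\Hom^*(L,L')=\HF^*(L,L')$
has Euler characteristic $-[L]\cdot[L']$. For transverse $L,L'$ it is the
cohomology of a complex generated by the intersection points. A point $p$
has degree
\[
 \theta_L(p)-\theta_{L'}(p)+\alpha_1+\alpha_2,
\]
where $\pi\alpha_1,\pi\alpha_2\in(0,\pi)$ are the angles from $T_pL$ to
$T_pL'$.
\item[(F2)] Morphism spaces are finite-dimensional, and there are natural
isomorphisms $\Hom^k(E,F)\cong\Hom^{2-k}(F,E)^\vee$.
\item[(F3)] If $C,L$ are graded spheres and $\tau_C$ is the Dehn twist in
$C$, then $\tau_C(L)\cong T_C(L)$, where
\[
 T_C(E)=\operatorname{Cone}\bigl(\Hom^*(C,E)\otimes C\longrightarrow E\bigr).
\]
\end{enumerate}
The functor $T_C$ is an autoequivalence, and $T_C(C)\cong C[-1]$
\cite{ST01}. We write $\chi(E,F)$ for the Euler characteristic of
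$\Hom^*(E,F)$, and call $E$ \emph{rigid} if $\Hom^1(E,E)=0$. Lagrangian
spheres are rigid.

\begin{lemma}\label{lem:index}
\begin{enumerate}
\item If $L,L'$ are graded spheres and $\Hom^k(L,L')\ne0$, then
\[
 \min\theta_L-\max\theta_{L'}\le k\le\max\theta_L-\min\theta_{L'}+2.
\]
\item Let $S,S'$ be graded special spheres with $\phi(S)\ge\phi(S')$. Then
$\Hom^k(S,S')=0$ for $k<0$. The same holds for $k=0$ unless $S=S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
An arbitrarily small Hamiltonian perturbation makes the spheres
transverse, so (1) follows from the degree formula in (F1).

This proves (2), except when $k=0$ and the phases are equal. After
rotating $\Omega$, we may then assume that $S,S'$ are distinct curves in
$X_0$. Their classes are linearly independent and lie in the tangent space
of $T$ at $t_0$, on which the intersection form is nondegenerate. Hence
there is a $t$ close to $t_0$ with $t\cdot S>0>t\cdot S'$. The spheres
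$S_t,S'_t$ of Lemma~\ref{lem:family} are isomorphic to $S,S'$, and the
first has strictly larger phase for $\Omega_t$. Now apply (1).
\end{proof}

\subsection{Special filtrations}

Let $\cP(\phi)\subset\cD$ be the extension closure of the graded special
Lagrangian spheres of phase $\phi$. Thus $\cP(\phi+1)=\cP(\phi)[1]$, and
Lemma~\ref{lem:index} gives
\begin{equation}\label{eq:vanishing}
 \Hom(\cP(\phi),\cP(\phi'))=0\qquad(\phi>\phi').
\end{equation}

Suppose that objects $C_i$ of a triangulated category satisfy
$\Hom^{<0}(C_i,C_j)=0$ and $\Hom(C_i,C_j)=\delta_{ij}\Lambda$. Then their
extension closure is the heart of a bounded $t$-structure on the
triangulated subcategory they generate. This heart has finite length, and
its simple objects are the $C_i$. See \cite{AN09,KY14}; for an infinite
collection, apply the statement to its finite subsets.

By Lemma~\ref{lem:index}, this applies to $\cP(\phi)$. Its short exact
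sequences are the exact triangles of $\cD$ with all three terms in
$\cP(\phi)$. Define the \emph{class} $[E]$ of $E\in\cP(\phi)$ to be the sum
of the homology classes of its composition factors. For
$E,F\in\cP(\phi)$, the space $\Hom^*(E,F)$ lies in degrees $0,1,2$, and
$\chi(E,F)=-[E]\cdot[F]$.

\begin{definition}\label{def:filtration}
A \emph{special filtration} of $E\in\cD$ is a sequence of maps
$0=E_0\to E_1\to\cdots\to E_n\cong E$ whose cones are isomorphic to graded
special Lagrangian spheres $S_1,\ldots,S_n$ of non-increasing phases. Its
\emph{class} is $\sum[S_j]$, and its \emph{mass} is $\sum|Z([S_j])|$.
\end{definition}

Grouping the factors of equal phase gives a filtration with nonzero
factors $A_i\in\cP(\phi_i)$, where $\phi_1>\phi_2>\cdots$. We call these
the \emph{Harder-Narasimhan factors}. Conversely, by the octahedral axiom,
a filtration with factors in categories $\cP(\phi)$ of non-increasing
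phases can be refined to a special filtration.

\begin{lemma}\label{lem:unique}
The factors of a special filtration of $E$ are unique up to permuting
those of equal phase. If $n\ge1$, then $\Hom(S_1,E)\ne0$ and
$\Hom(E,S_n)\ne0$.
\end{lemma}

\begin{proof}
By \eqref{eq:vanishing}, the part of the filtration of phase greater than
$\phi$ is determined by $E$ up to unique isomorphism, for every $\phi$.
Hence the $A_i$ are determined, and the $S_j$ are their composition
factors. Distinct special spheres are not isomorphic, by
Lemma~\ref{lem:index}.

The sphere $S_1$ is a subobject of $A_1$. If $B$ is the cone of
$A_1\to E$, then $\Hom(S_1,B[-1])=0$ by \eqref{eq:vanishing}. Therefore
$\Hom(S_1,A_1)$ injects into $\Hom(S_1,E)$. The last assertion is dual.
\end{proof}

\subsection{Rigid objects}

The next two lemmas are versions of Mukai's lemma; see
\cite[Section~2]{HMS08}. We include the short proofs.

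\begin{lemma}\label{lem:mukai}
Let $A\to E\to B\to A[1]$ be an exact triangle with $\Hom(A,B)=0$. If $E$
is rigid, then so are $A$ and $B$.
\end{lemma}

\begin{proof}
By (F2), $\Hom^2(B,A)=0$. Hence any $a\in\Hom^1(A,A)$ and
$b\in\Hom^1(B,B)$ are compatible with the connecting map $B\to A[1]$, and
extend to a morphism from the triangle to its shift. The component
$E\to E[1]$ vanishes. It follows that $a$ factors through a map $A\to B$,
and that $b$ factors through a map $A[1]\to B[1]$. Both are zero.
\end{proof}

Let $\cA'\subset\cP(\phi)$ be the extension closure of some of the simple
objects. Suppose that $Z':H_2(X;\ZZ)\to\C$ is additive and maps the
classes of these simple objects into an open half-plane. Since $\cA'$ has
finite length, each of its objects has a Harder-Narasimhan filtration for
the argument of $Z'$. Each semistable factor has a Jordan-H\"older
filtration with $Z'$-stable factors \cite[Section~2]{Bri07}.

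\begin{lemma}\label{lem:stable-factors}
If $E\in\cA'$ is rigid, then the class of each of its $Z'$-stable factors
is a root.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mukai}, we may assume that $E$ is semistable. Work in
the abelian category of semistable objects with the same argument as $E$.
Let $F\subset E$ be stable, and let $A\subset E$ be the largest subobject
all of whose stable factors are isomorphic to $F$. Then $\Hom(A,E/A)=0$,
so $A$ and $E/A$ are rigid.

Thus $\chi(A,A)=2\dim\Hom(A,A)>0$. As $[A]$ is a multiple of $[F]$, we get
$\chi(F,F)>0$. On the other hand, $\Hom(F,F)=\Lambda$ gives
$\chi(F,F)\le2$. The intersection form is even, so $[F]^2=-2$. We conclude
by induction, applied to $E/A$.
\end{proof}

\section{Flops and reflection functors}
\label{sec:wall}

We return to the family $X_t$ of Section~\ref{subsec:family}, and put
$\cA=\cP(0)$ for the structure $\Omega$. Fix a smooth rational curve
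$C\subset X_0$ and write $s=s_C$. This reflection fixes $[\omega]$ and
$t_0$, so it acts on the germs of $B$ and $T$. We show that replacing $t$
by $st$ has the same effect on curves as on stable objects.

\subsection{The flop}

\begin{proposition}\label{prop:flop}
For $t$ sufficiently close to $t_0$ with $t\cdot C\ne0$, there is a graded
symplectomorphism $f_t$ of $(X,\omega)$ with the following properties.
\begin{enumerate}
\item It is a biholomorphism $X_t\to X_{st}$, acts on homology by $s$, and
preserves the gradings of curves.
\item The Calabi-Yau structures $f_t^*\Omega_{st}$ and $\Omega_t$ are
joined by a path.
\item It is graded Hamiltonian isotopic to $\tau_C^{-1}$ if $t\cdot C>0$,
and to $\tau_C$ if $t\cdot C<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first recall the elementary modification of Atiyah and Burns-Rapoport
\cite{Ati58,BuR75}. Let $\mathcal C\subset\cS$ be the union of the
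deformations of $C$ over $B_C$. Contracting them gives a family of
surfaces which is locally $xy=z^2-b^2$, where $b$ is an equation of $B_C$.
The family $\cS$ is one of its two small resolutions. The other has the
same central fibre $X_0$, and its period map is the reflection $s$. By
universality, it is $s^*\cS$. We obtain an automorphism of
$\cS\setminus\mathcal C$ which covers $s$ and is the identity on
$X_0\setminus C$. It acts by $s$ on the homology of the fibres outside
$B_C$.

Restricting to $T$ gives biholomorphisms $f_t:X_t\to X_{st}$ for
$t\cdot C\ne0$. They preserve the classes of the holomorphic two-forms,
hence the forms, and in particular $\omega$. As $t\to t_0$, they converge
smoothly to the identity on compact subsets of $X\setminus C$. Choose a
Weinstein disk bundle $U$ around $C$, and give $f_t$ the grading which is
close to the identity outside $U$.

Both $\kappa_t$ and $f_t^*\kappa_{st}$ are Ricci-flat K\"ahler forms on
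$X_t$. The K\"ahler cone is convex, so Yau's theorem joins $\Omega_t$ to
$f_t^*\Omega_{st}$ through Calabi-Yau structures with imaginary part
$\beta_t$. Along this path, the phase of a fixed graded plane is either a
constant integer or never an integer. The phase function reached at the
end differs from the pullback of that of $\Omega_{st}$ by a constant even
integer. Evaluating on a complex line of phase zero outside $U$ shows that
this integer is zero. This proves (1) and (2). It also shows that
\begin{equation}\label{eq:levels}
 \begin{gathered}
 \text{$f_t$ takes planes with $\Omega_t$-phase in $(j,j+1)$}\\
 \text{to planes with $\Omega_{st}$-phase in $(j,j+1)$}
 \end{gathered}
 \qquad(j\in\ZZ).
\end{equation}

Outside a smaller disk bundle, the graph of $f_t$ is close to the
diagonal, so it is given by a small closed one-form. This form is exact,
because $H^1(X\setminus C;\R)=0$. Cutting off a primitive gives a small
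Hamiltonian diffeomorphism $g$ of $X$ such that $g^{-1}f_t$ has compact
support in the interior of $U$. By Seidel's theorem, every compactly
supported symplectomorphism of $T^*S^2$ is isotopic, through such maps, to
a power of the Dehn twist \cite{Sei98}. Hence $f_t$ is graded Hamiltonian
isotopic to $\tau_C^k$ for some $k\in\ZZ$.

To find $k$, use the spheres of Lemma~\ref{lem:family}(2). By (F3),
\[
 \Hom^*(C_{st},f_t(C_t))\cong\Hom^*(C,C[-k])
\]
is nonzero in degrees $k$ and $k+2$. Suppose that $t\cdot C>0$. For
$\Omega_{st}$, the phase of $C_{st}$ lies in $(-1,0)$, and that of
$f_t(C_t)$ lies in $(0,1)$ by \eqref{eq:levels}. Lemma~\ref{lem:index}(1)
gives $-2<k$ and $k+2<2$, so $k=-1$. If $t\cdot C<0$, the two intervals
are exchanged. Then $0<k$ and $k+2<4$, so $k=1$.
\end{proof}

\begin{corollary}\label{cor:twists}
If $V$ and $L$ are vanishing cycles, then so are $\tau_V^{\pm1}(L)$.
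\end{corollary}

\begin{proof}
After an isotopy, $V$ is special of phase zero for some member of $\cK$.
Apply Proposition~\ref{prop:flop} to that member, with $C=V$. Parts (2)
and (3) show that pullback by $\tau_V$ preserves $\cK$.
\end{proof}

\subsection{The reflection functor}

\begin{lemma}\label{lem:reflection}
Suppose that $t\cdot C>0$. Then $T_C$ gives a bijection from the
isomorphism classes of $st$-stable objects of $\cA$ to those of $t$-stable
objects. It acts on their classes by $s$.
\end{lemma}

\begin{proof}
Put
\[
 \cX=\{E\in\cA:\Hom(E,C)=0\},\qquad \cY=\{E\in\cA:\Hom(C,E)=0\}.
\]
The first is closed under quotients and the second under subobjects. Since
$C$ is simple and $st\cdot C<0<t\cdot C$, the $st$-stable objects lie in
$\cX$ and the $t$-stable objects lie in $\cY$.

If $E\in\cX$, then $\Hom^*(C,E)$ lies in degrees $0$ and $1$, by (F2). The
evaluation map $\Hom(C,E)\otimes C\to E$ is injective, because $C$ is
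simple. The long exact cohomology sequence therefore gives $T_CE\in\cA$
and
\[
 [T_CE]=[E]-\chi(C,E)[C]=s[E].
\]
Moreover $\Hom(C,T_CE)\cong\Hom(C[1],E)=0$, so $T_CE\in\cY$. The dual
argument gives $T_C^{-1}\cY\subset\cX$. Thus $T_C:\cX\to\cY$ is an
equivalence, and it preserves short exact sequences with all terms in
these subcategories.

Let $E\in\cX$ and suppose that $T_CE$ is $t$-stable. Then
$st\cdot[E]=0$. Given $0\ne F\subsetneq E$, let $F'$ be the kernel of the
surjection $F\to\Hom(F,C)^\vee\otimes C$. It lies in $\cX$, since
$\Hom^1(C,C)=0$. If $F'=0$, then $F$ is a sum of copies of $C$, and
$st\cdot[F]<0$. Otherwise $F'$ and $E/F'$ are nonzero objects of $\cX$.
Then $T_CF'$ is a nonzero proper subobject of $T_CE$, and
\[
 st\cdot[F]\le st\cdot[F']=t\cdot[T_CF']<0 .
\]
So $E$ is $st$-stable.

Conversely, suppose that $E$ is $st$-stable, and let $Q$ be a nonzero
proper quotient of $T_CE$. The cokernel $Q'$ of $\Hom(C,Q)\otimes C\to Q$
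lies in $\cY$. If $Q'=0$, then $t\cdot[Q]>0$. Otherwise $Q'$ and the
kernel of $T_CE\to Q'$ are nonzero objects of $\cY$. Then $T_C^{-1}Q'$ is
a nonzero proper quotient of $E$, and
$t\cdot[Q]\ge t\cdot[Q']=st\cdot[T_C^{-1}Q']>0$. So $T_CE$ is $t$-stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
By Lemma~\ref{lem:finite}, there are finitely many effective roots on
$X_0$ of degree below any given bound. We may therefore use induction on
the degree of $\delta$.

Suppose first that $\delta$ is the class of a smooth rational curve $C$.
For $t$ near $t_0$ with $t\cdot\delta=0$, the only curve of class $\delta$
in $X_t$ is $C_t$, which is isomorphic to $C$ in $\cD$. The object $C$ is
simple, hence $t$-stable. It is the only object of $\cA$ of class
$\delta$, because the composition factors of any such object form an
effective divisor of class $[C]$.

Otherwise, choose $C$ as in Lemma~\ref{lem:descent}. Take $t$ so close to
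$t_0$ that Lemma~\ref{lem:family}(2) and Proposition~\ref{prop:flop} apply
to $C$, and that the theorem holds for $s\delta$ and $st$.

If $t\cdot C=0$, both assertions are vacuous. Indeed, $C_t$ is a curve in
$X_t$ and $\delta\cdot C<0$, so $X_t$ has no irreducible curve of class
$\delta\ne[C]$. If $E\in\cA$ has class $\delta$, then $\chi(C,E)>0$, so
$\Hom(C,E)$ or $\Hom(E,C)$ is nonzero. Thus $C$ is a proper subobject or
quotient of $E$, and $E$ is not $t$-stable.

If $t\cdot C>0$, then $f_t^{-1}$ gives a bijection from the graded smooth
rational curves of class $s\delta$ in $X_{st}$ to those of class $\delta$
in $X_t$. By Proposition~\ref{prop:flop} and (F3), it acts on their
isomorphism classes in $\cD$ as $T_C$. By Lemma~\ref{lem:reflection},
$T_C$ also gives a bijection from the $st$-stable objects of class
$s\delta$ to the $t$-stable objects of class $\delta$. Both assertions now
follow from the inductive hypothesis.

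If $t\cdot C<0$, the same argument applies with $T_C^{-1}$ in place of
$T_C$, using Lemma~\ref{lem:reflection} with $t$ and $st$ exchanged.
\end{proof}

\section{Deforming the filtration}
\label{sec:filtrations}

Let $\Omega_u$, $0\le u\le1$, be a smooth path of Calabi-Yau structures.
From now on a subscript $u$ refers to this path, and we write $Z_u$ and
$\cP_u(\phi)$ accordingly. If $\delta$ is a root and $\pi\phi$ is an
argument of $Z_u(\delta)$, we can continue this argument to any other
parameter $u'$. We call the result the \emph{transport} of $\phi$. By
Lemma~\ref{lem:finite}(2),
\begin{equation}\label{eq:lipschitz}
 \text{$\phi$ and $\log|Z_u(\delta)|$ change by at most $K|u-u'|$ under
 transport.}
\end{equation}

\subsection{Nearby Calabi-Yau structures}

\begin{proposition}\label{prop:nearby}
Fix $u_0$ and $m>0$. The following hold for all $u$ sufficiently close
to $u_0$.
\begin{enumerate}
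\item Let $S$ be a graded special sphere for $\Omega_u$ with
$|Z_u([S])|\le m$, and let $\phi_0$ be the transport of its phase to
$u_0$. Then $S$ lies in $\cP_{u_0}(\phi_0)$.
\item Let $\phi_0\in\R$, and let $A\in\cP_{u_0}(\phi_0)$ be rigid with
$|Z_{u_0}([A])|\le m$. Then $A$ has a special filtration for $\Omega_u$,
of class $[A]$. The phase of each factor is transported to $\phi_0$
at~$u_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Delta_m$ be the finite set of roots in Lemma~\ref{lem:finite}(1).
Fix $\delta\in\Delta_m$, and let $\pi\phi(u)$ be a continuous argument of
$Z_u(\delta)$. It is unique up to a change which amounts to an even shift
in $\cD$. Put $\phi_0=\phi(u_0)$ and
\[
 \beta'_u=\Im\bigl(e^{-i\pi\phi(u)}\Omega_u\bigr),\qquad t(u)=[\beta'_u].
\]
Apply Section~\ref{subsec:family} and Theorem~\ref{thm:wall} to the
structure $e^{-i\pi\phi_0}\Omega_{u_0}$, for which
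$\cA=\cP_{u_0}(\phi_0)$. The root $\delta$ has positive degree, so it is
effective, and $t(u)\cdot\delta=0$.

The special spheres for $\Omega_u$ of phase $\phi(u)$ are the smooth
rational curves in $X_{\beta'_u}$. By Lemma~\ref{lem:family}(1), a
Hamiltonian isotopy takes them to the smooth rational curves in
$X_{t(u)}$. It respects their gradings, by continuity of the phase on the
bundle of complex lines. Hence, for $u$ close to $u_0$,
\begin{equation}\label{eq:dictionary}
 \begin{gathered}
 \text{the special spheres for $\Omega_u$ of class $\delta$ and phase
 $\phi(u)$ are, up to}\\
 \text{isomorphism, the $t(u)$-stable objects of $\cP_{u_0}(\phi_0)$ of
 class $\delta$.}
 \end{gathered}
\end{equation}
Since $\Delta_m$ is finite, one neighbourhood of $u_0$ serves for all
$\delta\in\Delta_m$. This proves~(1).

For (2), let $\cA'\subset\cP_{u_0}(\phi_0)$ be the extension closure of
the simple objects with classes in $\Delta_m$. It contains $A$ and is
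closed under subobjects and quotients. By \eqref{eq:lipschitz}, if
$K|u-u_0|<\frac12$, then $Z_u$ maps the classes of its simple objects into
the open half-plane centred on $e^{i\pi\phi_0}$. Thus $A$ has a filtration
with $Z_u$-stable factors $F_j$ of non-increasing phases in
$(\phi_0-\frac12,\phi_0+\frac12)$.

By Lemma~\ref{lem:stable-factors}, each $[F_j]$ is a root. It satisfies
$Z_{u_0}([F_j])\in(0,m]\,e^{i\pi\phi_0}$, so it belongs to $\Delta_m$, and
the phase of $F_j$ is transported to $\phi_0$. Taking $\delta=[F_j]$
above, $Z_u$-stability of $F_j$ is the same as $t(u)$-stability. By
\eqref{eq:dictionary}, $F_j$ is isomorphic to a special sphere for
$\Omega_u$ with this class and phase.
\end{proof}

\begin{theorem}\label{thm:deformation}
Let $E\in\cD$ be a nonzero rigid object. If $E$ has a special filtration
for $\Omega_0$, then it has one for every $\Omega_u$, and the class of the
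filtration is independent of $u$.
\end{theorem}

\begin{proof}
Let $I\subset[0,1]$ be the set of parameters for which $E$ has a special
filtration. For $u\in I$, let $m(u)$ be its mass, which is well defined by
Lemma~\ref{lem:unique}.

Let $u_0\in I$, and let $A_i\in\cP_{u_0}(\phi_i)$ be the Harder-Narasimhan
factors of $E$. They are rigid, by \eqref{eq:vanishing} and
Lemma~\ref{lem:mukai}. For $u$ close to $u_0$,
Proposition~\ref{prop:nearby}(2) gives a special filtration of each $A_i$,
with phases within $K|u-u_0|$ of $\phi_i$. The $\phi_i$ are strictly
decreasing, so these filtrations combine to a special filtration of $E$.
Hence $I$ is open, and the class of the filtration is locally constant.

If $\delta_j$ are the classes of the new factors, then
$m(u_0)=\sum|Z_{u_0}(\delta_j)|$, because the factors coming from each
$A_i$ are all transported to the phase $\phi_i$. By \eqref{eq:lipschitz},
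\[
 |\log m(u)-\log m(u_0)|\le K|u-u_0|
\]
for $u$ close to $u_0$. Since this holds at every $u_0\in I$, the function
$\log m$ is $K$-Lipschitz on every interval contained in $I$.

It remains to show that $[0,u_1)\subset I$ implies $u_1\in I$. On this
interval the mass is at most $m=e^Km(0)$, so the classes of all factors
lie in the finite set $\Delta_m$. The possible phases of these roots at
$u_1$ form a finite set modulo $2$. Let $\eta>0$ be the least gap between
two distinct such phases.

Choose $u<u_1$ so close to $u_1$ that $K(u_1-u)<\eta/2$ and that
Proposition~\ref{prop:nearby}(1) applies at $u_1$. Let $S_1,\ldots,S_n$ be
the factors of $E$ for $\Omega_u$. Then $S_j\in\cP_{u_1}(\phi'_j)$, where
$\phi'_j$ is the transport of $\phi(S_j)$. We have
$\phi'_j-\phi'_{j+1}>-\eta$, and therefore $\phi'_j\ge\phi'_{j+1}$.
Refining this filtration gives a special filtration for $\Omega_{u_1}$.
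\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By definition, $L$ is isomorphic to a graded sphere which is special for
some member of $\cK$. For that member it has a special filtration with one
factor, of class $[L]$. Since $L$ is rigid, we may apply
Theorem~\ref{thm:deformation} to each smooth piece of a path to $\Omega$.
This gives the required filtration and the equality $\sum[S_j]=[L]$.

Uniqueness is Lemma~\ref{lem:unique}. That lemma also gives
$\Hom(S_1,L)\ne0$ and $\Hom(L,S_n)\ne0$, so the bounds on the phases
follow from Lemma~\ref{lem:index}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thomas-yau}]
Suppose that $L\cong L_0$ with $L_0$ special, and that $S,S'$ satisfy
\eqref{eq:unstable}. Lemma~\ref{lem:index} gives
$\phi(S)\le\phi(L_0)\le\phi(S')$. All three phases are then equal, and the
same lemma gives $S=L_0=S'$. Hence $L$ is stable. The sphere $L_0$ is
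unique by Lemma~\ref{lem:unique}.

Conversely, suppose that $L$ is not isomorphic to a special sphere, so
that $n\ge2$ in Theorem~\ref{thm:main}. The pair $S_1,S_n$ satisfies
\eqref{eq:unstable} by Lemma~\ref{lem:unique}. If $S_1=S_n$, then all the
phases are equal, so $L$ lies in some $\cP(\phi)$ and has $S_1$ both as a
quotient and as a proper subobject. The composite $L\to S_1\to L$ is then
nonzero and not invertible, contradicting $\Hom(L,L)=\Lambda$. Thus
$S_1\ne S_n$, and $L$ is unstable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Take $\epsilon\le\frac13$. By Theorem~\ref{thm:main}, the phases of the
factors of $L$ lie in an interval of length less than $\epsilon$. Their
classes sum to $[S]$, so after an even shift this interval contains
$\phi(S)$. The mass of $L$ is therefore at most $2|Z([S])|$, and the
classes of its factors lie in a finite set of roots depending only on $S$.

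Decrease $\epsilon$ so that any root in this set with a phase within
$\epsilon$ of $\phi(S)$ has phase exactly $\phi(S)$. Then $S$ and the
$S_j$ are curves in the same complex structure, and $\sum S_j$ is an
effective divisor of class $[S]$. The only such divisor is $S$, so $n=1$
and $L\cong S$.
\end{proof}

\end{document}
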